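\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Cone}{\mathrm{Cone}}

\begin{document}
\title[Harmonic maps at bounded distance]{Harmonic maps at bounded distance in negative curvature: sharp criteria and arbitrary convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To\v{s}i\'c proved that a Lipschitz map between pinched Hadamard manifolds is at bounded distance from a harmonic map if (1) it grows linearly on average and (2) pre-images of thin cones have small harmonic measure. We remove (1), and in (2) we replace ``small'' by ``less than $1/2$'', which is optimal. The method also gives a necessary and sufficient condition: a coarse Lipschitz map from a complete manifold to a pinched Hadamard manifold is at bounded distance from a harmonic map exactly when its iterated spherical averages stay at bounded distance from it. We characterize by a condition of BMO type the maps for which existence survives all quasi-isometric embeddings of the target, and we decide uniqueness for them. As applications, the nearest-point projection to every closed convex set is at bounded distance from a harmonic map, and every quasi-isometric embedding between pinched Hadamard manifolds has a harmonic coarse left inverse. The latter proves a conjecture of To\v{s}i\'c.
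\end{abstract}
\maketitle

\section{Introduction}
Say that two maps $f,g:X\to Y$ are \emph{near} each other if $\sup_X d(f,g)<\infty$. Schoen conjectured, and Markovi\'c \cite{M2} proved, that every quasi-isometry of $\HH^2$ is near a harmonic map. The same holds for real hyperbolic spaces \cite{M3,LM}, for rank one symmetric spaces \cite{BH1}, and, by Benoist--Hulin \cite{BH2}, for quasi-isometric embeddings between pinched Hadamard manifolds. These are the complete simply connected manifolds of dimension at least two whose sectional curvature, after rescaling, lies in $[-b^2,-1]$. Singular targets were treated in \cite{SW,GZ}.

To\v{s}i\'c \cite[Theorem 1]{T2} extended the existence theorem to Lipschitz maps that are \emph{non-collapsing}. Let $\sigma_{x,R}$ be the harmonic measure of $\partial B_R(x)$ seen from $x$, and for $\xi\in\partial_\infty Y$ put $\Cone(y\xi,\theta)=\{y'\neq y:\measuredangle_y(\xi,y')<\theta\}$. The two requirements are the following, uniformly in $x$ and $\xi$.
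\begin{itemize}
\item[(NC1)] For some $c>0$ and all large $R$, we have $\int d(f(x),f(z))\,d\sigma_{x,R}(z)\geq cR$.
\item[(NC2)] For each $\varepsilon>0$ there is $\theta>0$ with $\sigma_{x,R}(f^{-1}\Cone(f(x)\xi,\theta))<\varepsilon$ for all large $R$.
\end{itemize}
We show that (NC1) can be dropped, and that (NC2) is needed for only one $\varepsilon<\frac12$.

\begin{theorem}\label{t:cone}
Let $f:X\to Y$ be a Lipschitz map between pinched Hadamard manifolds. Suppose that for some $\theta,k>0$,
\begin{equation}\label{e:half}
\sup_{x\in X,\ \xi\in\partial_\infty Y}\ \limsup_{R\to\infty}\ \sigma_{x,R}\Big(f^{-1}\big(\Cone(f(x)\xi,\theta)\setminus B_k(f(x))\big)\Big)<\frac12.
\end{equation}
Then $f$ is near a harmonic map. This is false if $<\frac12$ is replaced by $\leq\frac12$.
\end{theorem}

Riestenberg--Smillie \cite[Problem 2]{RS}, following Gromov, ask which coarse Lipschitz maps are near harmonic maps. For pinched Hadamard targets we give a necessary and sufficient condition. For a locally bounded Borel map $g:X\to Y$, let $Ag(x)$ be the center of mass of the measure $g_*\sigma_{x,1}$.

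\begin{theorem}\label{t:iff}
Let $X$ be a complete connected non-compact Riemannian manifold, let $Y$ be a pinched Hadamard manifold, and let $f:X\to Y$ be continuous and coarse Lipschitz. Then $f$ is near a harmonic map if and only if $\sup_n\sup_X d(A^nf,f)<\infty$.
\end{theorem}

Iterated centers of mass were used by Jost \cite{J} and Sturm \cite{St2} to construct harmonic maps, by letting the averaging scale tend to zero. Here the scale is fixed. By comparison, the criterion in \cite[Corollary 3.3]{GZ} requires solving the harmonic map equation on an exhaustion of $X$.

We next turn to projections.

\begin{theorem}\label{t:proj}
Let $X$ and $Y$ be pinched Hadamard manifolds.
\begin{enumerate}
\item For every non-empty closed convex set $C\subseteq X$, the nearest-point projection $r:X\to C$ is near a harmonic map $X\to X$. The distance is bounded in terms of the pinching constants alone.
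\item For every quasi-isometric embedding $\iota:Y\to X$ there is a harmonic map $h:X\to Y$ such that $h\circ\iota$ is near the identity.
\end{enumerate}
\end{theorem}

Part (1) was known for convex hulls of certain sets of small dimension \cite{T1}, and for the large convex sets called admissible in \cite{T2}. Part (2) with $Y=\HH^2$ is \cite[Conjecture 1.2]{T1}, which was proved there for $X=\HH^n$.

\subsection{More precise results}
From now on $Y$ is a pinched Hadamard manifold. Unless we say otherwise, $X$ is any connected non-compact Riemannian manifold, possibly incomplete, and $f:X\to Y$ is only assumed continuous. We write $\sigma_{x,U}$ for the harmonic measure on the boundary of an open set $U\ni x$. Its mass $|\sigma_{x,U}|$ is at most $1$, and equals $1$ if $U\Subset X$. We write $d_C$ for the distance to a set $C$.

\begin{definition}
Let $K\geq1$. The map $f$ is \emph{$K$-balanced} if, for each $x\in X$ and each non-empty closed convex $C\subset Y$ with $d_C(f(x))>K$, there is an open set $U\ni x$ such that $f(U)\subseteq B_K(f(x))$ and
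\begin{equation}\label{e:bal}
\int_{\partial U}\big(d_C(f(z))-d_C(f(x))\big)\,d\sigma_{x,U}(z)\geq-K\big(1-|\sigma_{x,U}|\big).
\end{equation}
\end{definition}

Harmonic maps pull convex functions back to subharmonic ones \cite{I}, so they are $K$-balanced for every $K$: take $U$ to be a small ball. Conversely, one mean value inequality for each pair $(x,C)$ is enough for existence.

\begin{theorem}[Interior estimate]\label{t:bal}
Let $f$ be $K$-balanced. On every smooth domain $\Omega\Subset X$, the harmonic map $h_\Omega$ with boundary values $f$ satisfies $d(h_\Omega,f)\lesssim K$. The same bound holds for some harmonic map $h:X\to Y$. In particular, a map is near a harmonic map if and only if it is near a balanced map.
\end{theorem}

Our applications use a subclass that is easier to recognize. Recall the Gromov product $(y|z)_w=\frac12(d(w,y)+d(w,z)-d(y,z))$.

\begin{definition}
The map $f$ is \emph{diffuse} if
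\[
\|f\|_*:=\sup_{p\in Y}\ \sup_{x\in U\Subset X}\ \int_{\partial U}(f(z)|p)_{f(x)}\,d\sigma_{x,U}(z)<\infty .
\]
\end{definition}

A continuous map near a diffuse map is diffuse. For maps into a geodesic, the condition says that $\int|f-f(x)|\,d\sigma_{x,U}$ is bounded, which is a form of bounded mean oscillation.

\begin{theorem}\label{t:diffuse}
Let $f:X\to Y$ be continuous.
\begin{enumerate}
\item If $f$ is diffuse, then it is $(2\|f\|_*+3)$-balanced. Hence some harmonic map $h$ satisfies $d(h,f)\lesssim1+\|f\|_*$.
\item The map $f$ is diffuse if and only if $g\circ f$ is near a harmonic map for every quasi-isometric embedding $g$ of $Y$ into a pinched Hadamard manifold.
\item If $f$ is diffuse, the harmonic map near $f$ is unique if and only if, from every starting point, almost every Brownian path in $X$ has unbounded image under $f$.
\end{enumerate}
\end{theorem}

In \cite[Theorem 4]{T2} existence is also proved for \emph{weakly non-collapsing} maps. For these, the ball $B_{\omega(R)}(f(x))$ is removed from the cone in (NC2), where $\omega(R)\to\infty$ and $\omega(R)=o(R)$. Under (NC1) we prove the converse, together with uniqueness.

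\begin{theorem}\label{t:linear}
Let $f$ be a Lipschitz map between pinched Hadamard manifolds that satisfies \textup{(NC1)}. The following are equivalent: $f$ is near a harmonic map; $f$ is weakly non-collapsing; $f$ is diffuse. When they hold, the harmonic map is unique.
\end{theorem}

\subsection{Comparison with stability}
Let $X$ be complete with Ricci curvature bounded below, and let $P_t$ be its heat semigroup. Riestenberg--Smillie \cite{RS} call a coarse Lipschitz map \emph{stable} if, for some $t>0$,
\begin{equation}\label{e:stable}
P_t(d_p\circ f)-d_p\circ f\geq1\quad\text{for all }p\in Y.
\end{equation}
They prove that stable maps are near harmonic maps, and \eqref{e:bal} is modeled on their condition. They allow any proper Hadamard space as a target, and our results do not cover that generality.

For pinched Hadamard targets, every continuous stable map is diffuse (Remark \ref{r:stable}). The converse fails: the projection of $\HH^2$ to a half-plane is diffuse, but it is almost constant on arbitrarily large balls, so it satisfies neither \eqref{e:stable} nor (NC1). We also show in \S\ref{s:sol} that $1$ cannot be replaced by $0$ in \eqref{e:stable}. This is why \eqref{e:bal} uses convex sets rather than points.

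\subsection{Organization and a brief outline}
After the preliminaries in \S\ref{s:prelim}, we prove Theorems \ref{t:bal} and \ref{t:iff} in \S\ref{s:interior}. As in \cite{BH2,T2,RS}, we work at a point where $d(f,h_\Omega)$ is maximal. The new ingredient is Lemma \ref{l:sep}. It bounds the distance between two far apart points from below by a sum of convex functions of each point, with no error term. No smoothing of $f$ and no boundary estimate is needed.

In \S\ref{s:diffuse} we give two other descriptions of diffuse maps and prove Theorem \ref{t:diffuse}. In \S\ref{s:nc} and \S\ref{s:proj} we prove Theorems \ref{t:cone}, \ref{t:linear} and \ref{t:proj}, by checking that the maps in question are diffuse. The counterexamples, including the one for Theorem \ref{t:cone}, are in \S\ref{s:ex}.

\subsection*{Notation}
\begin{itemize}
\item[--] Pinched Hadamard manifolds are scaled to have curvature in $[-b^2,-1]$. The constant implicit in $\lesssim$ depends only on $b$, and not on any dimension.
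\item[--] A map is coarse Lipschitz if there is $L$ such that $d(f(x),f(z))\leq L$ whenever $d(x,z)\leq1$.
\item[--] $W_t$ is Brownian motion on $X$ with generator $\Delta$, run up to its lifetime. Under $\PP_x$ it starts at $x$.
\item[--] $\tau_U$ is the first time $W_t$ lies in $X\setminus U$, or $\infty$ if there is none. Thus $\sigma_{x,U}(E)=\PP_x(\tau_U<\infty,\ W_{\tau_U}\in E)$. If $U\Subset X$, then $\E_x\tau_U<\infty$.
\end{itemize}

\section{Preliminaries on negative curvature and harmonic maps}\label{s:prelim}
In a pinched Hadamard manifold we have
\begin{gather}
\sin\tfrac12\measuredangle_w(y,z)\leq e^{-(y|z)_w},\label{e:angle}\\
e^{-(y|z)_w}\leq e^{-(y|p)_w}+e^{-(p|z)_w}.\label{e:strong}
\end{gather}
The first inequality follows from the hyperbolic law of cosines; see the proof of \cite[Claim 4.3]{T2}. The second holds in all $\mathrm{CAT}(-1)$ spaces \cite[Theorem 5.1]{NS}, and it implies
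\begin{equation}\label{e:hyp}
(y|z)_w\geq\min\big((y|p)_w,(p|z)_w\big)-\log2.
\end{equation}
If $q$ is the point of a closed convex set $C$ nearest to $y$, and $q'\in C$, then $\measuredangle_q(y,q')\geq\pi/2$ whenever this angle is defined. So \eqref{e:angle} gives
\begin{equation}\label{e:foot}
(y|q')_q\leq\tfrac12\log2.
\end{equation}
We often use the identities
\begin{equation}\label{e:id}
(z|w)_y+(z|y)_w=d(y,w),\qquad d_p(z)-d_p(y)=d(y,z)-2(z|p)_y.
\end{equation}

\begin{lemma}\label{l:chain}
Let $y_0,\dots,y_N,p\in Y$ satisfy $(y_N|p)_{y_0}\geq t>0$, and let $q\in[y_0,p]$ be at distance $t$ from $y_0$. Then $\sum_{n<N}e^{-(y_n|y_{n+1})_q}\geq\frac12$.
\end{lemma}
\begin{proof}
By \eqref{e:hyp}, $(y_N|q)_{y_0}\geq t-\log2$. Hence $(y_0|y_N)_q\leq\log2$, and we apply \eqref{e:strong} repeatedly.
\end{proof}

If $v^\perp$ is the component of $v$ orthogonal to $\nabla d_p$, Hessian comparison gives
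\begin{equation}\label{e:hess}
|v^\perp|^2\leq\nabla^2d_p(v,v)\leq b\coth(bd_p)|v^\perp|^2.
\end{equation}
Since $s\coth s\leq1+s$, the smooth function $\rho_p=\sqrt{1+d_p^2}-1$ satisfies
\begin{equation}\label{e:rho}
\rho_p\geq d_p-1,\qquad|\nabla\rho_p|\leq1,\qquad\nabla^2\rho_p(v,v)\leq(b+1)|v|^2.
\end{equation}

Centers of mass in $Y$ satisfy Jensen's inequality for continuous convex functions \cite{St1}. Together with a partition of unity, they also show that a coarse Lipschitz map into $Y$ is near a continuous map.

For a smooth domain $\Omega\Subset X$ there is a unique continuous map $h_\Omega:\overline\Omega\to Y$ that is harmonic in $\Omega$ and equals $f$ on $\partial\Omega$. For smooth data this is due to Hamilton \cite{H}. Continuous data follow by uniform approximation, since the distance between harmonic maps is subharmonic \cite{SY}. Cheng's local gradient estimate \cite{C}, elliptic regularity and the Arzel\`a--Ascoli theorem give the following standard fact; compare \cite[\S3.3]{BH2}.

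\begin{lemma}\label{l:limit}
Suppose that $d(h_\Omega,f)\leq M$ for all smooth domains $\Omega\Subset X$. Then, along some exhaustion of $X$, the maps $h_\Omega$ converge locally uniformly to a harmonic map $h$ with $d(h,f)\leq M$.
\end{lemma}

\section{Interior estimate}\label{s:interior}
Theorems \ref{t:bal} and \ref{t:iff} both rest on the following statement about $Y$.

\begin{lemma}\label{l:sep}
For each $K\geq1$ there is $M_0=M_0(K,b)$, with $K<M_0\lesssim K$, such that the following holds. Let $y_0,z_0\in Y$ and $M=d(y_0,z_0)\geq M_0$. Then there are closed convex sets $C_1,C_2$ such that the convex functions $\phi=d_{C_1}-K-1$ and $\psi=d_{C_2}-K-1$ satisfy $\phi(y_0)=\psi(z_0)=0$ and, for all $y\in\overline B_K(y_0)$,
\begin{align}
\phi(y)+\psi(z)&\leq\max\big(d(y,z)-M,\,-1\big)\quad\text{whenever }d(y,z)\leq M+1,\label{e:sep}\\
\phi(y)&\leq K\quad\text{and}\quad\psi(y)=-K-1.\label{e:flat}
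\end{align}
\end{lemma}

We deduce the two theorems first, and prove the lemma in \S\ref{s:sep}.

\subsection{Proof of Theorem \ref{t:bal}}
Write $h=h_\Omega$ and $M=\max_{\overline\Omega}d(f,h)$. By Lemma \ref{l:limit} it suffices to show that $M<M_0$. Suppose not. The set $Z$ where the maximum is attained is a compact subset of $\Omega$. Choose $x\in Z$ at which the continuous function $w(x)=\E_x\tau_\Omega$ is smallest. Apply Lemma \ref{l:sep} to $y_0=f(x)$ and $z_0=h(x)$, and let $U$ be given by \eqref{e:bal} for $C=C_1$. Define
\[
\Phi=\begin{cases}\phi(f(W_{\tau_U}))&\text{if }\tau_U<\infty,\\K&\text{otherwise,}\end{cases}
\qquad\Psi=\psi\big(h(W_{\tau_U\wedge\tau_\Omega})\big).
\]
Then $\E_x\Phi\geq0$ by \eqref{e:bal}, and $\E_x\Psi\geq0$ because $\psi\circ h$ is subharmonic.

If $\tau_\Omega\leq\tau_U$, then $h(W_{\tau_\Omega})=f(W_{\tau_\Omega})\in\overline B_K(y_0)$, so $\Phi+\Psi\leq-1$ by \eqref{e:flat}. If $\tau_U<\tau_\Omega$, then $\Phi+\Psi\leq0$ by \eqref{e:sep}, and the inequality is strict unless $W_{\tau_U}\in Z$. Therefore, almost surely, $\tau_U<\tau_\Omega$ and $W_{\tau_U}\in Z$. The strong Markov property now gives
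\[
w(x)=\E_x\tau_U+\E_xw(W_{\tau_U})>\min_Zw,
\]
contrary to the choice of $x$.\qed

\subsection{Proof of Theorem \ref{t:iff}}
Let $L$ be the coarse Lipschitz constant of $f$.

Suppose first that $h$ is harmonic and $d(f,h)\leq D$. Put $K=L+2D+1$, so that $h(\overline B_1(x))\subset B_K(h(x))$ for all $x$. We claim that $d(g,h)\leq M_0$ on $X$ implies $d(Ag,h)\leq M_0$ on $X$. Otherwise $M=d(h(x),Ag(x))>M_0$ at some $x$. Apply Lemma \ref{l:sep} to $y_0=h(x)$ and $z_0=Ag(x)$. By \eqref{e:sep}, $\phi\circ h+\psi\circ g<0$ on $\partial B_1(x)$. But both terms have non-negative $\sigma_{x,1}$-mean, the first by subharmonicity and the second by Jensen's inequality. This proves the claim. Since $D<M_0$, we get $d(A^nf,f)\leq M_0+D$ for all $n$.

Conversely, suppose that $g_n=A^nf$ satisfies $d(g_n,f)\leq D$ for all $n$, and again put $K=L+2D+1$. Fix $\Omega$ and write $h=h_\Omega$. By Lemma \ref{l:limit} it suffices to show that $d(f,h)\leq M_0+D+1$.

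On a relatively compact domain containing the closed $1$-neighborhood of $\Omega$, choose a function $v$ with $0\leq v\leq\frac12$ whose Laplacian is a positive constant. Since $\E_x\tau_{B_1(x)}$ is bounded below on compact sets, there is $\delta\in(0,\frac12]$ such that
\begin{equation}\label{e:v}
\int v\,d\sigma_{x,1}\geq v(x)+\delta\quad\text{for all }x\in\overline\Omega.
\end{equation}
The numbers $m_n=\sup_{\overline\Omega}(d(g_n,h)+v)$ are finite and non-negative, so $m_n<m_{n+1}+\delta$ for some $n$. Hence there is $x\in\overline\Omega$ with
\begin{equation}\label{e:mn}
m_n<M+v(x)+\delta,\qquad\text{where }M=d(g_{n+1}(x),h(x)).
\end{equation}
If $M<M_0$, then $m_n<M_0+1$ and we are done.

Suppose that $M\geq M_0$. Then $x\in\Omega$, because $M_0>D$. Apply Lemma \ref{l:sep} to $y_0=g_{n+1}(x)$ and $z_0=h(x)$. Both $f$ and $g_n$ map $\overline B_1(x)$ into $\overline B_K(y_0)$. With $\tau=\tau_{B_1(x)}$, we claim that
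\[
\phi(g_n(W_\tau))+\psi(h(W_{\tau\wedge\tau_\Omega}))<\delta+v(x)-v(W_\tau).
\]
The right side lies in $(-\frac12,1]$. If $\tau_\Omega\leq\tau$, the left side is at most $-1$ by \eqref{e:flat}. Otherwise \eqref{e:mn} shows that $d(g_n,h)(W_\tau)-M$ is less than the right side, and \eqref{e:sep} gives the claim.

The left side has non-negative expectation, by Jensen's inequality and subharmonicity. The right side has non-positive expectation by \eqref{e:v}. This is a contradiction.\qed

\subsection{Proof of Lemma \ref{l:sep}}\label{s:sep}
We enlarge a ball away from one of its boundary points while keeping it convex. This idea is due to Anderson \cite{A}. Put $\varepsilon=1/(b+3)$.

\begin{claim}\label{c:oval}
Let $m,q\in Y$ with $\ell=d(m,q)\geq6/\varepsilon$, and let $C=C(m,q)=\{d_m\leq\ell+\varepsilon\rho_q\}$. Then:
\begin{enumerate}
\item $C$ is closed and convex, and it contains $\overline B_\ell(m)$;
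\item if $q\in[m,y]$, then $d_C(y)=d(q,y)$;
\item if $y\notin C$, then $d_C(y)\leq d_m(y)-\ell-\measuredangle_m(y,q)^2$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $F=d_m-\ell-\varepsilon\rho_q$. For a unit vector $v$ based away from $m$, put $s=\langle v,\nabla d_m\rangle$. By \eqref{e:hess} and \eqref{e:rho},
\[
dF(v)^2+\nabla^2F(v,v)\geq(s^2-2\varepsilon)+\big(1-s^2-\varepsilon(b+1)\big)=0.
\]
So $e^F$ is locally convex away from $m$. The function $\max(e^F,1)$ is constant near $m$, and is therefore convex on $Y$. This gives (1).

We have $F(q)=0$ and $\nabla F(q)=\nabla d_m(q)$. Thus each segment from $q$ into $C$ makes an angle of at least $\pi/2$ with $\nabla d_m(q)$. This gives (2).

For (3), let $\alpha=\measuredangle_m(y,q)$, and let $y^*$ be the point at distance $\ell+\alpha^2$ from $m$ on the ray through $y$. Euclidean comparison gives $d(q,y^*)\geq2\ell\sin(\alpha/2)\geq12\alpha/(\pi\varepsilon)$. Since $144/\pi^2\geq2\varepsilon+\alpha^2$, we get $1+d(q,y^*)^2\geq(1+\alpha^2/\varepsilon)^2$. This says that $\varepsilon\rho_q(y^*)\geq\alpha^2$, so $y^*\in C$. By convexity $y$ lies beyond $y^*$ on the ray, and (3) follows.
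\end{proof}

Now set
\[
T=K+1,\quad\ell_1=6/\varepsilon,\quad S=1+(4T+2\ell_1)/\varepsilon,\quad M_0=2T+2\ell_1+S.
\]
On $[y_0,z_0]$, let $q_1,m,q_2$ be the points at distances $T$, $T+\ell_1$, $M-T$ from $y_0$. Then $\ell_2:=d(m,q_2)=M-2T-\ell_1\geq S+\ell_1$. Put $C_i=C(m,q_i)$.

Claim \ref{c:oval}(2) gives $\phi(y_0)=\psi(z_0)=0$. Also $\overline B_K(y_0)\subset\overline B_{\ell_2}(m)\subset C_2$, and \eqref{e:flat} follows.

Let $y,z$ be as in \eqref{e:sep}. If $z\in C_2$, then $\phi(y)+\psi(z)\leq K-T=-1$. Assume that $z\notin C_2$. Then
\[
\ell_2+\varepsilon\big(d(q_2,z)-1\big)<d(m,z)\leq(T+\ell_1)+K+(M+1)=\ell_2+4T+2\ell_1,
\]
so $d(q_2,z)<S$. Thus $(z|q_2)_m\geq\ell_2-S\geq\ell_1$. Likewise $(y|y_0)_m\geq T+\ell_1-K\geq\ell_1$. By \eqref{e:angle}, the angles $\alpha_1=\measuredangle_m(y,q_1)$ and $\alpha_2=\measuredangle_m(z,q_2)$ are less than $1$.

We have $\measuredangle_m(y,z)\geq\pi-\alpha_1-\alpha_2$, and $-\log\cos s\leq s^2$ on $[0,1]$. So \eqref{e:angle} also gives
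\[
2(y|z)_m\leq-2\log\cos\frac{\alpha_1+\alpha_2}2\leq\alpha_1^2+\alpha_2^2.
\]
Finally $y\notin C_1$, since $d_{C_1}(y_0)>K$. Applying Claim \ref{c:oval}(3) to both points,
\[
\phi(y)+\psi(z)\leq d(m,y)+d(m,z)-\alpha_1^2-\alpha_2^2-(\ell_1+\ell_2+2T)\leq d(y,z)-M.
\]
This proves the lemma.\qed

\section{Diffuse maps}\label{s:diffuse}
We first give two other descriptions of diffuse maps and some basic examples. We then prove the three parts of Theorem \ref{t:diffuse} in turn.

\begin{proposition}\label{p:equiv}
For a continuous map $f:X\to Y$ the following are equivalent, with constants that depend only on one another.
\begin{enumerate}
\item[(a)] The map $f$ is diffuse.
\item[(b)] There are $k>0$ and $\kappa<1$ such that, for all $x$ and $p$,
\[
\PP_x\big((f(W_t)|p)_{f(x)}\geq k\text{ for some }t\big)\leq\kappa.
\]
\item[(c)] There are $c\in(0,1]$ and $D\geq0$ such that, for all $p$ and all $x\in U\Subset X$,
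\[
\int\big(d_p(f(z))-d_p(f(x))\big)\,d\sigma_{x,U}(z)\geq c\int d(f(x),f(z))\,d\sigma_{x,U}(z)-D.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Assume (a). Then (c) holds with $c=1$, by \eqref{e:id}. For (b), put $k=2\|f\|_*+1$ and apply Markov's inequality on $U=\{z\in\Omega:(f(z)|p)_{f(x)}<k\}$. Letting $\Omega$ exhaust $X$ gives (b) with $\kappa=\frac12$.

Assume (b). We iterate in the manner of John--Nirenberg \cite{JN}. The triangle inequality for $y,y',y''$ can be written as $(y''|p)_y\leq(y'|p)_y+(y''|p)_{y'}$. By the strong Markov property, $(f(W_t)|p)_{f(x)}$ therefore reaches $nk$ with probability at most $\kappa^n$. Hence $\|f\|_*\leq k/(1-\kappa)$.

Assume (c), and put $K=\max(1,4D/c)$ and $\lambda=c/4$. Fix $x\in U\Subset X$, a point $p$, and $0<t\leq d(f(x),p)$. Let $q\in[f(x),p]$ be at distance $t$ from $f(x)$. Put $\tau_0=0$ and $y_n=f(W_{\tau_n})$, where $\tau_{n+1}$ is the first exit time from $U\cap f^{-1}(B_K(y_n))$ after $\tau_n$. Let $N$ be the first index with $\tau_N=\tau_U$. It is finite because the path is continuous.

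Condition on the path up to time $\tau_n$, on the event $n<N$. Let $s$ be the conditional probability that $n+1<N$, and let $S=(d_q(y_{n+1})-d_q(y_n))/K\in[-1,1]$. If $n+1<N$, then $d(y_n,y_{n+1})=K$. So (c) gives $\E S\geq cs-c/4$. Since $e^{-\lambda S}\leq1-\lambda S+\lambda^2$ and $e^{-\lambda}\geq\lambda c$,
\[
\E\big[e^{-\lambda S}\mathbf 1_{n+1<N}\big]\leq1-\lambda\Big(cs-\frac c4\Big)+\lambda^2-e^{-\lambda}(1-s)\leq1-\frac{c^2}8.
\]
Summing the resulting geometric series,
\[
\E_x\sum_{n<N}e^{-\lambda d_q(y_n)/K}\leq8c^{-2}e^{-\lambda t/K}.
\]
Also $(y_n|y_{n+1})_q\geq\max(0,d_q(y_n)-K)\geq\lambda d_q(y_n)/K-\lambda$. By Lemma \ref{l:chain} and Markov's inequality,
\[
\PP_x\big((y_N|p)_{y_0}\geq t\big)\leq16e^{\lambda}c^{-2}e^{-\lambda t/K}.
\]
For $t>d(f(x),p)$ this probability is zero. Integrating in $t$ gives (a).
\end{proof}

\begin{lemma}\label{l:id}
If $X$ is a pinched Hadamard manifold and $c_0=1/(2b+2)$, then $d_p-c_0\rho_x$ is subharmonic for all $p,x\in X$. Consequently $\|\mathrm{id}_X\|_*\lesssim1$.
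\end{lemma}
\begin{proof}
Let $n=\dim X\geq2$. By \eqref{e:hess} and \eqref{e:rho}, $\Delta d_p\geq n-1\geq n/2\geq c_0\Delta\rho_x$. So the identity satisfies Proposition \ref{p:equiv}(c) with $c=D=c_0$.
\end{proof}

\begin{lemma}\label{l:comp}
Let $g:Y\to Y'$ be a continuous map between pinched Hadamard manifolds such that, for some $\Lambda\geq1$ and all $w,y,z$,
\begin{equation}\label{e:comp}
(g(y)|g(z))_{g(w)}\leq\Lambda(y|z)_w+\Lambda.
\end{equation}
If $f$ is diffuse, then $\|g\circ f\|_*$ is bounded in terms of $\Lambda$ and $\|f\|_*$.
\end{lemma}
\begin{proof}
Let $k,\kappa$ be as in Proposition \ref{p:equiv}(b) for $f$. Given $x\in X$ and $p\in Y'$, let
\[
E=\{z\in X:(gf(z)|p)_{gf(x)}\geq\Lambda k+\Lambda+1\}.
\]
If $z_0\in E$, then \eqref{e:hyp} and \eqref{e:comp} give $(f(z)|f(z_0))_{f(x)}\geq k$ for all $z\in E$. So Brownian motion from $x$ hits $E$ with probability at most $\kappa$, and $g\circ f$ satisfies (b).
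\end{proof}

A quasi-isometric embedding $g$ between geodesic Gromov hyperbolic spaces satisfies \eqref{e:comp}, and also the reverse bound $(y|z)_w\leq\Lambda(g(y)|g(z))_{g(w)}+\Lambda$, for some $\Lambda$ \cite[Chapter 5, Proposition 15]{GH}. Thus, for a continuous quasi-isometric embedding $g:Y\to Y'$,
\begin{equation}\label{e:qi}
f\text{ is diffuse}\iff g\circ f\text{ is diffuse}.
\end{equation}

\subsection{Existence: proof of Theorem \ref{t:diffuse}(1)}
Put $K=2\|f\|_*+3$, $y=f(x)$ and $U=f^{-1}(B_K(y))$. Let $C$ be closed and convex with $d_C(y)>K$. For $z\in\partial U$, the point $y'=f(z)$ is at distance $K$ from $y$. Let $q,q'$ be the projections of $y,y'$ to $C$. By \eqref{e:foot} and \eqref{e:id},
\[
(q|q')_y\geq K-\tfrac12\log2\geq(y'|q')_y-\tfrac12\log2.
\]
So \eqref{e:hyp} gives $(y'|q')_y\leq(y'|q)_y+\frac32\log2$. Therefore
\[
d_C(y')=K+d(y,q')-2(y'|q')_y\geq d_C(y)+K-3-2(y'|q)_y.
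\]
Fatou's lemma, applied to $U\cap\Omega$ as $\Omega$ exhausts $X$, gives $\int(f(z)|q)_y\,d\sigma_{x,U}(z)\leq\|f\|_*$. The left side of \eqref{e:bal} is thus at least
\[
(K-3)|\sigma_{x,U}|-2\|f\|_*=-(K-3)(1-|\sigma_{x,U}|).
\]
So $f$ is $K$-balanced, and Theorem \ref{t:bal} applies.\qed

\subsection{The converse: proof of Theorem \ref{t:diffuse}(2)}
Every quasi-isometric embedding is near a continuous one, so one direction follows from \eqref{e:qi} and part (1).

For the other, we use that $Y$ embeds quasi-isometrically into some $\HH^N$, by Bonk--Schramm \cite{BS}. By \eqref{e:qi} we may therefore assume that $Y=\HH^N$. We first make the hypothesis uniform by a category argument, and then stretch $\HH^N$ along a geodesic segment.

Let $\mathcal G$ be the group of bi-Lipschitz homeomorphisms of $\HH^N$. Define the distance between $g$ and $g'$ as the logarithm of the bi-Lipschitz constant of $g'g^{-1}$. This pseudometric vanishes exactly when $g'g^{-1}$ is an isometry.

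Given a Cauchy sequence, we may post-compose its terms with isometries so that they fix a common point. By Arzel\`a--Ascoli, a subsequence then converges locally uniformly, together with its inverses. Since Lipschitz constants are lower semicontinuous, the limit is also a limit in the pseudometric. So $\mathcal G$ is complete.

Let $\mathcal G_D$ be the set of $g\in\mathcal G$ such that
\begin{equation}\label{e:GD}
\int d_p(gf(z))\,d\sigma_{x,U}(z)\geq d_p(gf(x))-D\quad\text{for all }p\text{ and all }x\in U\Subset X.
\end{equation}
This condition is preserved by post-composition with isometries and by locally uniform limits, so $\mathcal G_D$ is closed. If $gf$ is within $D/2$ of a harmonic map, then $g\in\mathcal G_D$. By hypothesis, the sets $\mathcal G_D$ with $D\in\mathbb N$ cover $\mathcal G$. By Baire's theorem one of them contains a ball, say around $g_0$. By \eqref{e:qi} we may replace $f$ with $g_0f$. Then there are $D,\eta>0$ such that \eqref{e:GD} holds for every $(1+\eta)$-bi-Lipschitz $g$.

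Fix $x\in U\Subset X$, put $y=f(x)$, and let $p\neq y$. Use Fermi coordinates $(t,\varrho,\vartheta)$ about the line through $y$ and $p$, with $t(y)=0$ and $t(p)=T>0$. The metric is $\cosh^2\!\varrho\,dt^2+d\varrho^2+\sinh^2\!\varrho\,d\vartheta^2$. Put $s(t)=\min(\max(t,0),T)$. The map
\[
g(t,\varrho,\vartheta)=(t+\eta s(t),\varrho,\vartheta)
\]
is $(1+\eta)$-bi-Lipschitz. The distance from $y'=(t,\varrho,\vartheta)$ to the point $t_0$ of the axis is $\varrho+|t-t_0|+O(1)$, with an absolute error. Hence $(y'|p)_y=s(t)+O(1)$, and
\[
d(gy',gp)-d(gy,gp)=d_p(y')-d_p(y)-\eta(y'|p)_y+O(1+\eta).
\]
Let $I$ and $J$ be the integrals on the left and right of Proposition \ref{p:equiv}(c). By \eqref{e:GD} at the point $gp$, and by \eqref{e:id},
\[
I-\tfrac\eta2(J-I)\geq-D-O(1+\eta).
\]
This is (c) with $c=\eta/(2+\eta)$. The case $p=y$ of (c) is trivial, so $f$ is diffuse.\qed

\subsection{Uniqueness: proof of Theorem \ref{t:diffuse}(3)}
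For an open ball $E\subset Y$, let $s_E(x)$ be the $\PP_x$-probability that $f(W_t)$ stays in $E$ for all $t$. By L\'evy's zero--one law,
\begin{equation}\label{e:levy}
\text{either }s_E\equiv0\quad\text{or}\quad\sup s_E=1.
\end{equation}

Suppose first that $\sup s_E=1$ for some $E$. Choose points $p_1\neq p_2$ in $Y$. Choose continuous maps $g_i:Y\to Y$ that send $\overline E$ to $p_i$ and equal the identity outside a compact set. The maps $f_i=g_if$ are near $f$, so they are diffuse. Their Dirichlet solutions $h_{i,\Omega}$ are therefore within a fixed distance $M$ of $f_i$. Subharmonicity on $\Omega\cap f^{-1}(E)$ gives
\[
d(h_{i,\Omega}(x),p_i)\leq M(1-s_E(x))
\]
on that set. Taking $s_E(x)$ close to $1$, we see that Lemma \ref{l:limit} produces two different harmonic maps near $f$.

Suppose now that $s_E\equiv0$ for all $E$, and that $h_1\neq h_2$ are harmonic maps near $f$. We show that Brownian paths from suitable points are mapped close to a geodesic, which contradicts diffuseness.

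Put $u=d(h_1,h_2)$, $a=\sup u$ and $K=2\|h_1\|_*+2$. Given $0<\delta<a/2$, choose $x$ with $u(x)>a-\delta$, and put $y_0=h_1(x)$. Choose $p,q$ at distance $K+2a$ from $y_0$ so that $p,h_1(x),h_2(x),q$ lie on a geodesic in this order. Choose $\Omega\ni x$ so large that $h_1(W_t)$ leaves $B_K(y_0)$ before time $\tau_\Omega$ with $\PP_x$-probability at least $1-\delta$. Let
\begin{gather*}
U=\Omega\cap\{u>a/2\}\cap h_1^{-1}(B_K(y_0)),\qquad\tau=\tau_U,\\
V=d(p,h_1)+u+d(h_2,q)-d(p,q).
\end{gather*}
Then $V\geq0$ and $V(x)=0$. On $\overline U$, the three segments of the broken geodesic $p,h_1,h_2,q$ have length at least $a/2$. Below, $\Lambda$ denotes various constants that depend only on $a$ and $b$.

Let $\pi-\theta_i$ be the angle of the broken geodesic at $h_i$. Toponogov's hinge comparison with curvature $-b^2$ gives $\theta_i^2\leq\Lambda V$. Let $dh_i^\perp$ be the component of $dh_i$ orthogonal to $[h_1,h_2]$. The second variation formula, as in \cite{SY}, and comparison with curvature $-1$ give
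\[
\Delta u\geq\tanh(u/2)\big(|dh_1^\perp|^2+|dh_2^\perp|^2\big).
\]
By \eqref{e:hess}, $\Delta d(p,h_1)\leq\Lambda(|dh_1^\perp|^2+\theta_1^2|dh_1|^2)$, and similarly for $d(h_2,q)$. With $e=|dh_1|^2+|dh_2|^2$, we obtain
\[
\Delta V\leq\Lambda\Delta u+\Lambda eV\quad\text{on }U.
\]
Put $Q=\int_0^\tau e(W_t)\,dt$. It\^o's formula gives
\[
\E_x\big[\exp(-\Lambda Q)V(W_\tau)\big]\leq\Lambda\,\E_x\int_0^\tau\Delta u(W_t)\,dt\leq\Lambda\delta.
\]
Since $\Delta d(y_0,h_i)^2\geq2|dh_i|^2$, we have $\E_xQ\leq(K+a)^2$. Hence $V(W_\tau)\to0$ in probability as $\delta\to0$. Subharmonicity of $u$ also gives $\PP_x(u(W_\tau)=a/2)\leq2\delta/a$.

So, with probability tending to $1$, the point $y=h_1(W_\tau)$ satisfies $d(y_0,y)=K$ and $(p|q)_y\leq V(W_\tau)/2\leq1$. In that case
\[
(y|p)_{y_0}+(y|q)_{y_0}=K-(p|q)_y\geq2\|h_1\|_*+1.
\]
But the left side is non-negative and has expectation at most $2\|h_1\|_*$. For small $\delta$ this is a contradiction.\qed

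\section{Non-collapsing maps}\label{s:nc}
In this section $X$ is a pinched Hadamard manifold and $f$ is $L$-Lipschitz.

\subsection{Proof of Theorem \ref{t:cone}}
We verify Proposition \ref{p:equiv}(b). Existence then follows from Theorem \ref{t:diffuse}, and sharpness is shown in \S\ref{s:half}. The point is that a path whose image goes deep into a cone is more likely than not to end in it. The constant $\frac12$ plays the same role as in the John--Str\"omberg characterization of BMO \cite{Str}.

By \eqref{e:angle} and \eqref{e:half}, after increasing $k$, there is $\varepsilon<\frac12$ such that
\begin{equation}\label{e:half2}
\limsup_{R\to\infty}\sigma_{x,R}\big(\{z:(f(z)|p)_{f(x)}\geq k\}\big)\leq\varepsilon\quad\text{for all }x,p.
\end{equation}
Fix $\eta>0$ with $\varepsilon<1-\varepsilon-2\eta$. Using Lemma \ref{l:id}, fix $\Lambda>\|\mathrm{id}_X\|_*/\eta$.

\begin{claim}\label{c:stay}
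Let $x,z\in X$, and let $z_R$ be the exit point from $B_R(x)$ of Brownian motion started at $z$. Then
\[
\liminf_{R\to\infty}\PP_z\big((f(z_R)|f(x))_{f(z)}\leq k+4L\Lambda\big)\geq1-\varepsilon-2\eta.
\]
\end{claim}
\begin{proof}
Let $z'$ be the exit point from $B_{R-d(x,z)}(z)\subseteq B_R(x)$. By Markov's inequality and the strong Markov property, with probability at least $1-2\eta$ we have both $(z'|x)_z\leq\Lambda$ and $(z_R|x)_{z'}\leq\Lambda$. The first bound gives $d(x,z')\geq R-2\Lambda$. The second then gives $d(z',z_R)\leq4\Lambda$. It remains to apply \eqref{e:half2} at the point $z$, with $p=f(x)$, to the law of $z'$.
\end{proof}

Fix $x$ and $p$. Let $T$ be the first time that $(f(W_t)|p)_{f(x)}$ reaches $k'=2k+4L\Lambda+1$. If $T<\infty$, the point $z=W_T$ satisfies $d(f(x),f(z))\geq k'$. On the event in Claim \ref{c:stay}, \eqref{e:id} gives $(f(z_R)|f(z))_{f(x)}\geq k+1$. Hence $(f(z_R)|p)_{f(x)}\geq k$ by \eqref{e:hyp}. The strong Markov property, Fatou's lemma and \eqref{e:half2} now give
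\[
\PP_x(T<\infty)\leq\frac{\varepsilon}{1-\varepsilon-2\eta}<1,
\]
as required.\qed

\subsection{Proof of Theorem \ref{t:linear}}
Let $f$ be diffuse. Then it is near a harmonic map by Theorem \ref{t:diffuse}. For any ball $E\subset Y$ and all large $R$, (NC1) gives $cR\leq\mathrm{diam}\,E+(1-s_E(x))LR$. So $s_E\leq1-c/L$, and $s_E\equiv0$ by \eqref{e:levy}. The harmonic map is therefore unique.

Next, given $k>1$, put $\theta=b/\sinh(bk)$. Let $p\in[y,\xi)$ be at distance $k$ from $y$. If $y'\in\Cone(y\xi,\theta)\setminus B_k(y)$, then the point of $[y,y']$ at distance $k$ from $y$ is within distance $1$ of $p$, by the lower curvature bound. So $(y'|p)_y\geq k-1$. For $y=f(x)$, the pre-image of this truncated cone thus has $\sigma_{x,R}$-measure at most $\|f\|_*/(k-1)$. Hence $f$ is weakly non-collapsing.

For the reverse implications, define
\[
\Gamma(R)=\sup_{x,p}\int(f(z)|p)_{f(x)}\,d\sigma_{x,R}(z).
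\]
We show that each of the other two conditions gives $\Gamma(R)=o(R)$, and that this makes $f$ diffuse.

We use the following discretization. Given $x\in U\subseteq B_R(x)$ and a step size $\ell$, put $z_0=x$, and let $z_{n+1}$ be the point where the Brownian path next leaves $B_\ell(z_n)$. Let $N$ be the first index for which $z_N$ is reached at or after time $\tau_U$. Then
\begin{equation}\label{e:steps}
d(z_N,W_{\tau_U})\leq2\ell,\qquad d(x,W_{\tau_U})\leq\ell N,\qquad\E_xN\leq\frac{R+\ell}{c_0(\sqrt{1+\ell^2}-1)}.
\end{equation}
The last bound holds by optional stopping: by Lemma \ref{l:id}, each step increases $d(x,z_n)$ on average by at least the denominator.

\emph{Step 1: $f$ is weakly non-collapsing.} Given $\varepsilon$, let $\theta$ be the corresponding angle. Off the truncated cone in the direction of $p$, \eqref{e:angle} bounds the Gromov product by $\max(\omega(R),\log(\pi/\theta))$. So $\Gamma(R)\leq\varepsilon LR+o(R)$. As $\varepsilon$ is arbitrary, $\Gamma(R)=o(R)$.

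\emph{Step 2: $f$ is near a harmonic map $h$.} Take $U=B_R(x)$ with $R\geq1$, take $\ell=1$, and put $y_n=h(z_n)$. The distances $d(y_n,y_{n+1})$ are bounded by a constant $K$. Let $q\in[y_0,p]$ be at distance $t>0$ from $y_0$. Then $d_q(y_n)$ is a submartingale with increments bounded by $K$. Kolmogorov's inequality for its martingale part gives
\[
\PP_x\Big(\min_{n\leq N}d_q(y_n)\leq t/2\Big)\leq4K^2t^{-2}\,\E_xN.
\]
Off this event, Lemma \ref{l:chain} shows that $(y_N|p)_{y_0}\geq t$ forces $N\geq\frac12e^{t/2-K}$. Hence $\PP_x((y_N|p)_{y_0}\geq t)=O(R/t^2)$, uniformly in $x$ and $p$. Integrating in $t$ and using \eqref{e:steps}, we get $\Gamma(R)=O(\sqrt R)$.

\emph{Step 3: $\Gamma(R)=o(R)$.} By (NC1) and \eqref{e:id}, there is $\ell$ such that $\int d_p\circ f\,d\sigma_{z,\ell}\geq d_p(f(z))+1$ for all $z$ and $p$. Use this step size with any $x\in U\Subset X$. Optional stopping and \eqref{e:steps} give
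\[
\E_xd_p(f(W_{\tau_U}))-d_p(f(x))\geq\E_xN-2L\ell\geq\frac{\E_xd(f(x),f(W_{\tau_U}))}{L\ell}-2L\ell.
\]
So $f$ is diffuse by Proposition \ref{p:equiv}(c).\qed

\begin{remark}\label{r:stable}
Step 3 also shows that a continuous stable map is diffuse, for $X$ complete with Ricci curvature bounded below. Take $z_n=W_{nt}$ and $N=\lceil\tau_U/t\rceil$, with $t$ as in \eqref{e:stable}. The Ricci bound makes $\ell=\sup_x\E_x\sup_{s\leq t}d(x,W_s)$ finite. The first two bounds in \eqref{e:steps} then hold in expectation, which is all that the argument needs.
\end{remark}

\section{Nearest-point projections to arbitrary convex sets}\label{s:proj}
We prove Theorem \ref{t:proj} by showing that a projection can increase Gromov products only by a constant.

\begin{claim}\label{c:proj}
Write $\bar y=r(y)$. For all $w,y,z\in X$ we have $(\bar y|\bar z)_{\bar w}\leq(y|z)_w+3$.
\end{claim}
\begin{proof}
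We may assume that $(\bar y|\bar z)_{\bar w}>3$, so that $d(\bar y,\bar w)>3$ and $d(\bar z,\bar w)>3$. By \eqref{e:foot}, both $(w|\bar y)_{\bar w}$ and $(y|\bar w)_{\bar y}$ are at most $\frac12\log2$. The first bound and \eqref{e:id} give $(w|\bar w)_{\bar y}>\frac32\log2$. The second bound and \eqref{e:hyp} then give $(y|w)_{\bar y}\leq\frac32\log2$. Therefore
\[
d(y,w)\geq d(y,\bar y)+d(\bar y,w)-3\log2\geq d(y,\bar y)+d(\bar y,\bar w)-4\log2.
\]
The same holds with $z$ in place of $y$. Add these two inequalities, and use $d(y,z)\leq d(y,\bar y)+d(\bar y,\bar z)+d(\bar z,z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:proj}]
By Claim \ref{c:proj} and Lemmas \ref{l:id} and \ref{l:comp}, we have $\|r\|_*\lesssim1$. So (1) follows from Theorem \ref{t:diffuse}(1).

For (2), the set $\iota(Y)$ is quasiconvex by the Morse lemma. In a pinched Hadamard manifold, the closed convex hull of a quasiconvex set lies in a bounded neighborhood of that set \cite[Proposition 2.5.4]{B}. Let $C$ be the closed convex hull of $\iota(Y)$. Then $\iota:Y\to C$ is a quasi-isometry, and it has a continuous quasi-inverse $j:C\to Y$.

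Both $j$ and the projection $r:X\to C$ satisfy \eqref{e:comp}, and hence so does $j\circ r$. By Lemmas \ref{l:id} and \ref{l:comp}, the map $j\circ r$ is diffuse. It is therefore near a harmonic map $h$. Finally, $h\circ\iota$ is near $j\circ r\circ\iota=j\circ\iota$, which is near the identity.
\end{proof}

\section{Two counterexamples}\label{s:ex}
\subsection{The constant in Theorem \ref{t:cone}}\label{s:half}
Take a non-zero harmonic $1$-form on a closed hyperbolic surface, and let $u:\HH^2\to\mathbb R$ be a primitive of its lift. Then $u$ is harmonic and Lipschitz. The martingale $u(W_t)$ is a time-changed Brownian motion.

By the ergodic theorem and the linear escape rate of $W_t$, the quadratic variation of $u(W_t)$ at time $\tau_{B_R(x)}$ is almost surely asymptotic to $aR$, for a constant $a>0$. So, for each $x$, the law of $(u-u(x))/\sqrt R$ under $\sigma_{x,R}$ tends to a non-degenerate centered Gaussian.

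Let $\gamma$ be a unit speed geodesic in $Y$, and put $f=\gamma\circ(2u+|u|)$. A cone with apex $f(x)$ and angle $\theta<\pi/2$ meets at most one of the two rays of $\gamma$ from $f(x)$. So the left side of \eqref{e:half} is at most $\frac12$.

Suppose that $f$ is near a harmonic map. The Busemann function that equals $-t$ at $\gamma(t)$ is convex and $1$-Lipschitz. So $\int(2u+|u|)\,d\sigma_{x,R}$ is bounded above as $R\to\infty$. This is impossible, because $\int u\,d\sigma_{x,R}=u(x)$ and $\int|u|\,d\sigma_{x,R}\to\infty$.

\subsection{Distance functions to points do not suffice}\label{s:sol}
The next example shows that \eqref{e:bal} cannot be restricted to points $C=\{p\}$. It also shows that a bounded error cannot be allowed there, even if the inequality is required on every $U\Subset X$.

\begin{proposition}
There is a $1$-Lipschitz map $f$ from a homogeneous $3$-manifold to $\HH^2$ with the following properties:
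\begin{enumerate}
\item $d_p\circ f$ is subharmonic for every $p\in\HH^2$;
\item $d_C\circ f$ is within $\frac12\log2$ of a subharmonic function for every non-empty closed convex $C$;
\item $f$ is not near any harmonic map.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $X=\mathrm{Sol}$, that is, $\mathbb R^3$ with the metric $e^{-2v}du^2+dv^2+e^{2v}dw^2$. Give $\HH^2$ the metric $e^{-2v}du^2+dv^2$, and let $f(u,v,w)=(u,v)$. The Laplacian of $X$ is $e^{2v}\partial_u^2+\partial_v^2+e^{-2v}\partial_w^2$. So, for a function $\phi$ on $\HH^2$,
\[
\Delta(\phi\circ f)=(\Delta\phi+\partial_v\phi)\circ f\geq(\Delta\phi-|\nabla\phi|)\circ f.
\]
Since $\Delta d_p=\coth d_p>1$ away from $p$, we get (1).

Let $\chi(t)=\frac12\log(1+e^{2t})$, so that $\chi''=(1-\tanh t)\chi'$. The signed distance $s$ to a geodesic has $\Delta s=\tanh s$, so $\chi\circ s\circ f$ is subharmonic. The function $d_C$ is the supremum of $0$ and of a family of such functions $s$. Hence $\chi\circ d_C\circ f$ is subharmonic. This gives (2), because $0\leq\chi(t)-t\leq\frac12\log2$ for $t\geq0$.

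Suppose that $h=(\hat u,\hat v)$ is harmonic with $d(h,f)\leq D$. Then $|\hat v-v|\leq D$ and $|\hat u-u|=O(e^v)$. The harmonic map equation gives
\[
\Delta(v-\hat v)=e^{-2\hat v}|\nabla\hat u|^2\geq e^{-2D}(\partial_u\hat u)^2\geq e^{-2D}\big(1+2\partial_u(\hat u-u)\big).
\]
Let $\eta\geq0$ be a smooth function with integral $1$, supported in $[-1,1]^3$. Multiply the inequality by $n^{-1}e^{-4n}\eta(e^{-2n}u,v/n,e^{-2n}w)$, and integrate by parts against the volume form $du\,dv\,dw$. The left side is $O(n^{-2})$, and the right side is $e^{-2D}+O(e^{-n})$. For large $n$ this is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} M. T. Anderson, \emph{The Dirichlet problem at infinity for manifolds of negative curvature}, J. Differential Geom. 18 (1983).
\bibitem{BH1} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometric maps between rank one symmetric spaces}, Ann. of Math. 185 (2017).
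\bibitem{BH2} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometric maps II: negatively curved manifolds}, J. Eur. Math. Soc. 23 (2021).
\bibitem{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).
\bibitem{B} B. H. Bowditch, \emph{Geometrical finiteness with variable negative curvature}, Duke Math. J. 77 (1995).
\bibitem{C} S.-Y. Cheng, \emph{Liouville theorem for harmonic maps}, Proc. Sympos. Pure Math. 36 (1980).
\bibitem{GH} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.
\bibitem{GZ} C.-Y. Guo and H.-C. Zhang, \emph{Harmonic representatives of quasi-isometric maps into non locally compact CAT(0) spaces}, arXiv:2612.20694.
\bibitem{H} R. S. Hamilton, \emph{Harmonic maps of manifolds with boundary}, Lecture Notes in Math. 471, Springer, 1975.
\bibitem{I} T. Ishihara, \emph{A mapping of Riemannian manifolds which preserves harmonic functions}, J. Math. Kyoto Univ. 19 (1979).
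\bibitem{JN} F. John and L. Nirenberg, \emph{On functions of bounded mean oscillation}, Comm. Pure Appl. Math. 14 (1961).
\bibitem{J} J. Jost, \emph{Equilibrium maps between metric spaces}, Calc. Var. Partial Differential Equations 2 (1994).
\bibitem{LM} M. Lemm and V. Markovi\'c, \emph{Heat flows on hyperbolic spaces}, J. Differential Geom. 108 (2018).
\bibitem{M3} V. Markovi\'c, \emph{Harmonic maps between 3-dimensional hyperbolic spaces}, Invent. Math. 199 (2015).
\bibitem{M2} V. Markovi\'c, \emph{Harmonic maps and the Schoen conjecture}, J. Amer. Math. Soc. 30 (2017).
\bibitem{NS} B. Nica and J. \v{S}pakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. 10 (2016); arXiv:1408.0250.
\bibitem{RS} J. M. Riestenberg and P. Smillie, \emph{Harmonic maps to Hadamard spaces and a universal higher Teichm\"uller space}, arXiv:2511.11469.
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Compact group actions and the topology of manifolds with non-positive curvature}, Topology 18 (1979).
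\bibitem{SW} H. Sidler and S. Wenger, \emph{Harmonic quasi-isometric maps into Gromov hyperbolic CAT(0)-spaces}, J. Differential Geom. 118 (2021).
\bibitem{Str} J.-O. Str\"omberg, \emph{Bounded mean oscillation with Orlicz norms and duality of Hardy spaces}, Indiana Univ. Math. J. 28 (1979).
\bibitem{St1} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).
\bibitem{St2} K.-T. Sturm, \emph{A semigroup approach to harmonic maps}, Potential Anal. 23 (2005).
\bibitem{T1} O. To\v{s}i\'c, \emph{Harmonic projections in negative curvature}, arXiv:2203.02578.
\bibitem{T2} O. To\v{s}i\'c, \emph{Harmonic projections in negative curvature II: large convex sets}, arXiv:2310.05796.
\end{thebibliography}
\end{document}
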